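\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lema}[dfn]{Lemma}
\newtheorem{pro}[dfn]{Proposition}
\newtheorem{coro}[dfn]{Corollary}
\newtheorem{rmrk}[dfn]{Remark}
\newcommand{\h}{\mathbf h}
\newcommand{\m}{\mathbf m}
\newcommand{\tr}{\mathbf t}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\bf\large Unitary processes with independent increments and\\
probabilistic models of product systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that every weakly continuous unitary process with stationary
independent increments acts on the vacuum as a product of classical random
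operators. More generally, every strongly continuous quantum dynamical
semigroup has quantum trajectories, and every Arveson system embeds in the
square integrable sections of a line bundle over a continuous product of
measure classes. The embedding cannot always be made onto: we construct a
unitary process whose noise has no factorizing maximal abelian algebra. This
answers a question of Tsirelson in the negative.
\end{abstract}

\section{Introduction}

The calculus of Hudson and Parthasarathy \cite{hp} constructs unitary
evolutions on $\h\otimes\Gamma$, with $\Gamma$ a symmetric Fock space, by
solving equations
\begin{equation}\label{hp}
dV_t=\sum_{\mu,\nu\ge0}V_tL^\mu_\nu\,\Lambda^\nu_\mu(dt),\qquad V_0=1 .
\end{equation}
Such a solution, an HP flow, has a classical model. The Fock space over $[0,t]$
is the $L^2$ space of finite sets of marked points. For bounded coefficients,
with $G=L^0_0$ and $L_j=L^j_0$, the image of $u\otimes\mathbf e(0)$ under $V_t$
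has the value
\begin{equation}\label{traj}
e^{s_1G}L_{j_1}e^{(s_2-s_1)G}\cdots L_{j_n}e^{(t-s_n)G}u
\end{equation}
at the set with points $s_1<\dots<s_n$ and marks $j_1,\dots,j_n$. Thus the flow
acts on the vacuum by random operators which multiply over adjacent intervals.
These are the quantum trajectories of Davies \cite{da}.

Sch\"urmann \cite{sch} proved that, for $\dim\h<\infty$, every weakly continuous
unitary process with stationary independent increments is an HP flow. Sahu,
Sch\"urmann and Sinha \cite{sss} treated infinite dimensional $\h$ under uniform
continuity and a Gaussian condition. The sequels \cite{ss,jss} exchange these
hypotheses for conditions on domains or on the dependence on time. Trajectories
for unbounded generators of Lindblad form were studied by Holevo \cite{ho}.
All these results start from a generator. A general quantum dynamical semigroup
need not have a generator of Lindblad form \cite{shw}, and its product system
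\cite{bh} need not be a Fock space \cite{po,arv}. Tsirelson \cite{ts1} and
Liebscher \cite{li} obtained large families of non-Fock product systems from
random sets and random fields, that is, from continuous products of measure
classes. Whether every continuous product of Hilbert spaces arises from measure
classes is asked in \cite[Section 10]{ts2}.

In this article we determine how much of the classical model survives when only
weak continuity is assumed. We prove that every quantum dynamical semigroup is
the mean of a continuous convolution semigroup of random operators (Theorem
\ref{kraus}). It is therefore the mean of a Markov process of pure states
(Corollary \ref{markov}). It follows that every Arveson system, including those
of type III, embeds in one made of sections of line bundles over measure
classes, and that no line bundle is needed when there is a unit (Theorem
\ref{embed}). For unitary processes this gives the general form of
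(\ref{traj}) (Theorem \ref{process}). We then show that embedding cannot be
improved to isomorphism, even with line bundles and even for the noise of a
unitary process (Theorem \ref{counter}). So Tsirelson's question has a negative
answer, while its version for embeddings, with line bundles allowed, has a
positive one.

Several tools come from earlier work. Our random operators are the strong random
operators of Skorohod \cite{sk}, taken up to scalar factors. The compactness
argument of Section 4 is modelled on the embedding of infinitely divisible laws
\cite{he}. The limit over partitions is that of \cite{bs,bm}. Section 7 combines
limits along trees as in Tsirelson and Vershik \cite{tv}, random sets as in
\cite{ts1,li}, and the method of random subspaces from quantum information
theory \cite{hlw,gfe}.

\section{Notation and Preliminaries}

Hilbert spaces are complex and separable, and inner products are linear on the
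right. For $A\in\B(\h\otimes\HH)$ and $V\in\B(\h,\h\otimes E)$ we define
$A(u,v)\in\B(\HH)$ and $V(u,v)\in E$ by
\[
\la x,A(u,v)y\ra=\la u\otimes x,A\,v\otimes y\ra,\qquad
\la x,V(u,v)\ra=\la u\otimes x,Vv\ra .
\]
A \emph{quantum dynamical semigroup} is a strongly continuous semigroup $(Z_t)$
of completely positive, trace non-increasing maps on the trace class
$\B_1(\h)$, with $Z_0$ the identity. A maximal abelian von Neumann subalgebra of
$\B(E)$ is called a \emph{masa} on $E$.

\subsection{Product Systems}

A \emph{product system} is a family of nonzero Hilbert spaces $(E_t)_{t>0}$ with
associative unitary identifications $E_s\otimes E_t=E_{s+t}$. It is an
\emph{Arveson system} if the $E_t$ form a measurable field and the product is
measurable. A \emph{unit} is then a measurable section of unit vectors with
$\omega_s\otimes\omega_t=\omega_{s+t}$. An \emph{embedding} is a family of
isometries $\Xi_t$ with $\Xi_{s+t}=\Xi_s\otimes\Xi_t$.

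\begin{dfn}
A product system is \emph{diagonalizable} if there are masas $\A_t$ on $E_t$ with
$\A_{s+t}=\A_s\bar\otimes\A_t$.
\end{dfn}

In that case $\A_t=L^\infty(X_t)$ for standard measure classes with
$X_{s+t}=X_s\times X_t$, that is, for a stationary continuous product of measure
classes. Let $L^2(X_t)$ be the space of half-densities $f\sqrt m$, where $m$ is
a measure in the class and $f\in L^2(m)$. We can identify $E_t$ with $L^2(X_t)$,
and the product takes the form
\[
(f\otimes g)(x,y)=c_{s,t}(x,y)f(x)g(y),\qquad |c_{s,t}|=1 .
\]
So $E_t$ consists of the sections of a multiplicative line bundle. If the
identifications can be chosen with $c=1$, we call $E$ a \emph{system of
half-densities}. Fock spaces and the systems of \cite{ts1} are of this kind.

\begin{dfn}
A \emph{presentation} of a product system $E$ is a family of isometries
$V_t:\h\to\h\otimes E_t$ such that
\begin{description}
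\item[(i)] $V_{s+t}=(V_s\otimes1)V_t$;
\item[(ii)] the semigroup $Z_t\rho=\Tr_{E_t}(V_t\rho V_t^*)$ is strongly
continuous;
\item[(iii)] the vectors $V_{t_1}(u_1,v_1)\otimes\dots\otimes V_{t_m}(u_m,v_m)$
with $\sum t_i=t$ are total in $E_t$.
\end{description}
It is \emph{spatial} if there are unit vectors with
$\omega_s\otimes\omega_t=\omega_{s+t}$ for which the semigroup
$T_t=(1\otimes\omega_t^*)V_t$ is strongly continuous.
\end{dfn}

In the spatial case $\rho\mapsto Z_t\rho-T_t\rho T_t^*$ is completely positive.
We quote the following existence theorem.

\begin{thm}[Arveson \cite{arv90,arv}]\label{arveson}
For every Arveson system there are a nonzero Hilbert space $\h$ and a measurable
family of unitaries $W_t:\h\otimes E_t\to\h$ with $W_{s+t}=W_t(W_s\otimes1)$.
The endomorphisms $x\mapsto W_t(x\otimes1)W_t^*$ form a $\sigma$-weakly
continuous semigroup.
\end{thm}

Hence $V_t=W_t^*$ is a presentation, and the vectors $V_t(u,v)$ are already total
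in $E_t$. If $E$ has a unit, this presentation is spatial. Indeed $T_t^*$ is then
a measurable semigroup of isometries, and so it is strongly continuous.

\section{Unitary processes with stationary and independent increments}

Let $U_{s,t}$, $0\le s\le t$, be unitaries on $\h\otimes\HH$, let $U_t=U_{0,t}$,
and let $\Omega\in\HH$ be a unit vector. Denote by $\HH_{s,t}$ the closed span of
the vectors
\[
U_{s_1,t_1}(u_1,v_1)\cdots U_{s_n,t_n}(u_n,v_n)\Omega,\qquad
s\le s_1\le t_1\le s_2\le\dots\le t_n\le t .
\]
We use the hypotheses of \cite{sss,ss}, with their labels.

\medskip\noindent{\bf Assumption A}
\begin{description}
\item[A1 (Evolution)] $U_{r,s}U_{s,t}=U_{r,t}$ for $r\le s\le t$.
\item[A2 (Independence)] Let $t_0\le\dots\le t_n$, and let $a_i$ be a polynomial
in the operators $U_{t_{i-1},t_i}(u,v)$ and their adjoints. Then the $a_i$ commute
and $\la\Omega,a_1\cdots a_n\Omega\ra=\prod_i\la\Omega,a_i\Omega\ra$.
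\item[A3 (Stationarity)] The expectation in $\Omega$ of a polynomial in the
$U_{s,t}(u,v)$ and their adjoints depends on $s,t$ only through $t-s$.
\item[Assumption B$'$ (Weak continuity)]
$\la\Omega,U_t(u,v)\Omega\ra\to\la u,v\ra$ as $t\to0$.
\item[Assumption D (Minimality)] $\bigcup_t\HH_{0,t}$ is dense in $\HH$.
\end{description}

The \emph{expectation semigroup} is defined by
$\la u,T_tv\ra=\la\Omega,U_t(u,v)\Omega\ra$.

\begin{rmrk}
\rm The Gaussian condition C of \cite{sss} asks that the expectation of every
product of three factors $(U_t-1)(u,v)$ or $(U_t^*-1)(u,v)$ be $o(t)$. In this
form it already forces uniform continuity. By the uniform boundedness principle
these expectations are at most $Ct$ for unit vectors and $t\le1$. For $\|u\|=1$
put $a=2-U_t(u,u)-U_t(u,u)^*\ge0$. Then
\[
\|(T_t-1)u\|^6\le\la\Omega,a\Omega\ra^3\le\la\Omega,a^3\Omega\ra\le8Ct .
\]
We therefore make no Gaussian assumption.
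\end{rmrk}

\begin{lema}\label{noise}
Under {\bf A} and {\bf B$'$} the spaces $E_t=\HH_{0,t}$ form a product system. It
has the spatial presentation $V_tv=(U_t\oplus1)(v\otimes\Omega)$ on
$\h\oplus\mathbb Ce_0$, with $\omega_t=\Omega$.
\end{lema}

\begin{proof}
Replace $U$ by $U\oplus1$, which satisfies the same assumptions and has $1$ among
its entries. For each partition of $[s,t]$ take the closed span of the vectors
$\prod_iU_{t_{i-1},t_i}(u_i,v_i)\Omega$. By {\bf A1} and the identity
$(AB)(u,v)=\sum_jA(u,e_j)B(e_j,v)$, these spaces increase under refinement. Their
union is dense in $\HH_{s,t}$. By {\bf A2} and {\bf A3}, the inner product of two
such vectors with the same partition factorizes and depends only on the lengths
of the intervals. This gives $\HH_{r,t}=\HH_{r,s}\otimes\HH_{s,t}$ and
$\HH_{s,t}=\HH_{0,t-s}$, as in \cite[Section 5]{sss}, together with (i) and
(iii). By {\bf B$'$}, $U_t(v\otimes\Omega)\to v\otimes\Omega$ in norm as $t\to0$.
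So both semigroups are strongly continuous.
\end{proof}

We call $E$ the \emph{noise} of the process.

\section{Random operators and expectation semigroups}

Fix an orthonormal basis $\{e_j\}$ of $\h$ and numbers $r_j>0$ with
$\sum r_j=1$. Let $\rho_0=\sum r_j|e_j\ra\la e_j|$, and let $P_n$ project onto
the first $n$ basis vectors. Let $\m$ be the Hilbert space of linear maps $K$
from the linear span of the $e_j$ to $\h$ such that
\[
|K|^2:=\sum_jr_j\|Ke_j\|^2<\infty,
\]
and let $S$ be its unit sphere. For each $n$, the map $(K,L)\mapsto KP_nL$ is
bounded and bilinear on $\m$.

A \emph{random operator} is a measurable map $K:X\to\m$ on a $\sigma$-finite
measure space such that $u\mapsto Ku$ extends to a contraction
$\widehat K:\h\to L^2(X;\h)$. Its values need not be bounded operators. Its
\emph{mean} is the completely positive map
\[
Z_K(|u\ra\la v|)=\int|Ku\ra\la Kv| .
\]
Its \emph{law} is the image of the measure $|K(x)|^2dx$ under $K/|K|$, a measure
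$\mu$ on $S$ of mass at most one. If $F(rK)=r^2F(K)$ for $r\ge0$, then
$\int F(K(x))\,dx=\int F\,d\mu$. In particular the identity map on $(S,\mu)$ is a
random operator with the same law and mean. For a contraction $T$, let
$\delta(T)$ be the law of the constant $T$ on a set of measure one.

If $K$ and $L$ are defined on $X$ and $Y$, their \emph{product} $KL$ on
$X\times Y$ is given by the contraction $(\widehat K\otimes1)\widehat L$. This
product is associative, and $Z_{KL}=Z_KZ_L$. Since $\widehat K$ is a contraction,
\begin{equation}\label{trunc}
\int|KL-KP_nL|^2\le\int|(1-P_n)L|^2=\Tr\big[(1-P_n)Z_L\rho_0\big].
\end{equation}

Now fix a quantum dynamical semigroup $(Z_t)$. Let $\mathcal L_t$ be the set of
laws with mean $Z_t$, and put
$\mathcal L^\tau=\{(t,\mu):0\le t\le\tau,\ \mu\in\mathcal L_t\}$. Measures carry
the weak topology. By Dini's theorem,
\[
\varepsilon_n(\tau):=\sup_{t\le\tau}\Tr\big[(1-P_n)Z_t\rho_0\big]^{1/2}
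\longrightarrow0 \qquad(n\to\infty).
\]
A \emph{block function} of random operators $K_1,\dots,K_m$ is a function
$\prod_Bf_B(K_B)$ on the product space. Here $B$ runs through a partition of
$\{1,\dots,m\}$ into intervals, $K_B$ is the ordered product of the $K_i$ with
$i\in B$, and each $f_B:\m\to\mathbb C$ is Lipschitz with $f_B(rK)=rf_B(K)$ for
$r\ge0$.

\begin{lema}\label{compact}
\begin{description}
\item[(i)] $\mathcal L^\tau$ is compact.
\item[(ii)] Let $K_i$ have the law $\mu_i\in\mathcal L_{t_i}$, and let $\Phi,\Psi$
be block functions, possibly for different partitions. Then
$\int\overline\Phi\Psi$ depends only on the $\mu_i$, and it is continuous on
$(\mathcal L^\tau)^m$.
\end{description}
\end{lema}

\begin{proof}
{\bf(i)} For $(t,\mu)\in\mathcal L^\tau$ we have
\[
\int|K-P_nKP_n|^2\,d\mu\le\varepsilon_n(\tau)^2+\sum_{j>n}r_j .
\]
As $S$ is bounded and $P_n\m P_n$ is finite dimensional, the laws are uniformly
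tight. The condition $\mu\in\mathcal L_t$ prescribes the integrals of
$\la e_i,Ke_j\ra\overline{\la e_k,Ke_l\ra}$. These functions are bounded and
continuous on $S$, and the prescribed values are continuous in $t$. So
$\mathcal L^\tau$ is closed, and Prokhorov's theorem applies.

{\bf(ii)} Form $\Phi_n$ and $\Psi_n$ by inserting $P_n$ between consecutive
factors of each $K_B$. Insert these projections one at a time, from the left. By
(\ref{trunc}), each insertion changes $K_B$ by at most $\varepsilon_n(m\tau)$ in
$L^2$. Different blocks depend on different variables. Hence $\Phi_n\to\Phi$ and
$\Psi_n\to\Psi$ in $L^2$, with bounds that do not depend on the laws. The function
$\overline{\Phi_n}\Psi_n$ is continuous, positively homogeneous of degree two in
each $K_i$, and bounded on $S^m$. Its integral is therefore a continuous function
of $(\mu_1,\dots,\mu_m)$, and we pass to the uniform limit.
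\end{proof}

If $\phi$ is bounded and Lipschitz on $S$, then $|K|\phi(K/|K|)$ is Lipschitz on
$\m$. Apply (ii) to this function and to $|K|$, with a single block. We find that
the law of $KL$ depends only on the laws $\mu,\nu$ of $K,L$. We denote it by
$\mu*\nu$. This convolution is associative and jointly continuous on
$\mathcal L^\tau\times\mathcal L^\tau$.

\begin{thm}\label{kraus}
Let $(Z_t)$ be any quantum dynamical semigroup.
\begin{description}
\item[(a)] There is a weakly continuous family $\mu_t\in\mathcal L_t$, $t\ge0$,
with $\mu_s*\mu_t=\mu_{s+t}$, such that each $\mu_t$ is invariant under
$K\mapsto e^{i\theta}K$.
\item[(b)] Suppose that $(T_t)$ is a strongly continuous semigroup on $\h$ and that
$Z_t-T_t\cdot T_t^*$ is completely positive. Then there is such a family with the
invariance replaced by $\mu_t\ge\delta(T_t)$.
\end{description}
\end{thm}

\begin{proof}
Let $\mathcal K_t\subset\mathcal L_t$ consist of the invariant laws in case (a),
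and of the laws that dominate $\delta(T_t)$ in case (b). We record four
properties.

First, $\mathcal K_t$ is not empty. In (a), multiply the operators of a Kraus
decomposition of $Z_t$ by a uniform phase. In (b), adjoin $T_t$ to a Kraus
decomposition of $Z_t-T_t\cdot T_t^*$.

Second, $\{(t,\mu):t\le\tau,\ \mu\in\mathcal K_t\}$ is compact. This follows from
Lemma \ref{compact}(i), since $t\mapsto\delta(T_t)$ is continuous.

Third, $\mathcal K_s*\mathcal K_t\subset\mathcal K_{s+t}$. This is clear in (a). In
(b), a law dominates $\delta(T)$ exactly when it is the law of a random operator
which equals $T$ on a set of measure one. If $K=T_s$ and $L=T_t$ on such sets,
then $KL=T_{s+t}$ on their product.

Fourth, $\mathcal K_0$ has a single element $\mu_0$, which is neutral for
convolution with every $\mathcal K_t$. Indeed, the mean determines the covariance
operator of a law on $\m$. For the identity map this is the projection onto
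$1\in\m$. So a law in $\mathcal L_0$ is a probability measure on the circle
$\{e^{i\theta}1\}$. It must be uniform in (a) and equal to $\delta(1)$ in (b).

The second and fourth properties show that $\nu_n\to\mu_0$ whenever
$\nu_n\in\mathcal K_{h_n}$ and $h_n\to0$. Choose $\nu_n\in\mathcal K_{1/n}$ and a
free ultrafilter $\mathcal U$ on $\mathbb N$, and put
\[
\mu_t=\lim_{\mathcal U}\nu_n^{*\lfloor nt\rfloor}\in\mathcal K_t,\qquad
\nu_n^{*0}=\mu_0 .
\]
The integer $\lfloor n(s+t)\rfloor-\lfloor ns\rfloor-\lfloor nt\rfloor$ is $0$ or
$1$. So joint continuity gives $\mu_s*\mu_t=\mu_{s+t}$. Since $\mu_h\to\mu_0$ as
$h\downarrow0$, the family is right continuous. If $\mu'$ is a limit point of
$\mu_{t-h}$ as $h\downarrow0$, then $\mu'\in\mathcal K_t$ and
$\mu'=\mu'*\mu_0=\mu_t$. This proves left continuity.
\end{proof}

\begin{coro}\label{markov}
Let $(Z_t)$ be any trace preserving quantum dynamical semigroup. There is a
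stochastically continuous Markov transition function $p_t$ on the projective
space of $\h$, mapping bounded continuous functions to continuous functions, such
that
\[
Z_t(|u\ra\la u|)=\int|v\ra\la v|\;p_t(u,dv),\qquad\|u\|=1 .
\]
\end{coro}

\begin{proof}
Let $p_t(u,\cdot)$ be the distribution of the ray of $Ku$ under the probability
measure $\|Ku\|^2\mu_t(dK)$. The displayed identity says that $\mu_t$ has mean
$Z_t$. Extend a bounded continuous function $F$ on the projective space to $\h$
by $F(\lambda u)=|\lambda|^2F(u)$. Then $p_tF(u)=\int F(Ku)\,d\mu_t$. This is
continuous in $u$, because $u\mapsto Ku$ is continuous into $L^2$. Moreover
\[
p_{s+t}F(u)=\iint F(KLu)\,d\mu_s(K)\,d\mu_t(L)=p_t(p_sF)(u).
\]
Finally $\int|\la u,v\ra|^2p_t(u,dv)=\la u,Z_t(|u\ra\la u|)u\ra\to1$ as $t\to0$.
\end{proof}

\section{Construction of the classical noise}

Fix $(\mu_t)$ as in Theorem \ref{kraus}. Let $\mathbb G$ be the multiplicative
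group $\mathbb C\setminus\{0\}$ in case (a), and $(0,\infty)$ in case (b). Let
$N_t\subset L^2(\mu_t)$ consist of the Borel functions on $\m$ with
$f(\lambda K)=\lambda f(K)$ for $\lambda\in\mathbb G$. Define $\xi\in N_t$ to be
$|K|$ in case (b), and $|K|$ times the phase of the first nonzero matrix entry of
$K$ in case (a). It vanishes only at $K=0$.

For a partition $\pi=(t_1,\dots,t_m)$ of $t$ into positive parts, put
\[
N_\pi=N_{t_1}\otimes\dots\otimes N_{t_m},\qquad
\xi_\pi=\xi\otimes\dots\otimes\xi .
\]
Let $\mathcal D_\pi$ be the algebra of bounded Borel functions on $\m^m$ which are
$\mathbb G$-invariant in each variable and vanish when one variable is $0$. It
acts on $N_\pi$ by multiplication, and $\xi_\pi$ is cyclic.

If $\pi'$ refines $\pi$, substitute for each variable of $\pi$ the product of the
corresponding variables of $\pi'$. Since $\mu_s*\mu_t=\mu_{s+t}$, this defines an
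isometry $N_\pi\to N_{\pi'}$. It also defines a $*$-homomorphism
$\mathcal D_\pi\to\mathcal D_{\pi'}$ modulo null functions, compatible with the
actions. The homomorphism need not be unital, as a product of nonzero operators
can vanish. Successive substitutions are consistent, because the product of
random operators is associative and is the $L^2$ limit (\ref{trunc}).

Let $C_t$ be the inductive limit of the $N_\pi$. All the $\mathcal D_\pi$ act on
$C_t$, and they generate an abelian von Neumann algebra $\A_t$. Concatenation of
partitions gives associative unitaries $C_s\otimes C_t=C_{s+t}$, since every
partition of $s+t$ has a refinement with a division point at $s$.

\begin{pro}\label{model}
$C$ is an Arveson system, and the $\A_t$ are masas with
$\A_{s+t}=\A_s\bar\otimes\A_t$. In case {\bf(b)}, $C$ is a system of
half-densities.
\end{pro}

\begin{proof}
\emph{Separability and measurability.} Let $\mathcal R$ be the countable set of
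functions $\ell(K)M(K/|K|)$, where $\ell$ is a matrix entry and $M$ is a monomial
in the entries and their conjugates. In case (a) we take only monomials invariant
under phases. These functions are Lipschitz and belong to every $N_t$. They are
total in $N_t$. For if $f\perp\mathcal R$, the complex measure
$\bar f\ell\,\mu_t$ annihilates all monomials; in case (a) the non-invariant ones
are annihilated by symmetry. The entries are bounded on $S$, so this measure is
zero for every $\ell$, and $f=0$.

For $f=(f_1,\dots,f_m)\in\mathcal R^m$ let
$[f;\pi]=f_1\otimes\dots\otimes f_m\in N_\pi$. We claim that
$\la[f;\pi],[f';\pi']\ra$ is continuous in the pair $(\pi,\pi')$ of partitions of
the same, variable, length. Along a convergent sequence of pairs we may assume
that the division points always lie in the same order. The inner product is then
an integral of two block functions over the common refinement, and Lemma
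\ref{compact}(ii) applies. A part of length zero does not change the integral,
since $\mu_0$ is carried by scalars of modulus one in $\mathbb G$. This proves
the claim.

In particular $[f;\pi]$ is norm continuous in $\pi$ for fixed $t$. So the sections
$t\mapsto[f;(q_1t,\dots,q_mt)]$, with rational $q_i$, form a countable family
which is total in each $C_t$. By the claim, their inner products are continuous,
and so is the inner product of one of them with a product of two others. Hence
$C$ is an Arveson system.

\emph{Maximality.} Let $q_\pi\in\A_t$ be the image of the unit of
$\mathcal D_\pi$. On a finer $N_{\pi'}$ it is the indicator of the set where
$\xi_\pi\ne0$. Thus $\mathcal D_{\pi'}\xi_\pi$ is dense in $q_\pi N_{\pi'}$, and
$\xi_\pi$ is cyclic for $\A_t$ on $q_\pi C_t$. An abelian von Neumann algebra with
a cyclic vector is a masa. Since $q_\pi$ is the identity on $N_\pi$, we have
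$q_\pi\uparrow1$, and so $\A_t$ is a masa. By construction the abelian algebra
$\A_{s+t}$ contains the masa $\A_s\bar\otimes\A_t$. Hence they are equal.

\emph{Half-densities.} In case (b), write $\A_t=L^\infty(X_t)$, and let $m_\pi$ be
the measure $a\mapsto\la\xi_\pi,a\xi_\pi\ra$ on $X_t$. The map
$a\xi_\pi\mapsto a\sqrt{m_\pi}$ is a unitary from $q_\pi C_t$ onto
$q_\pi L^2(X_t)$. These maps are consistent, because $\xi_\pi$ is a nonnegative
function times $\xi_{\pi'}$ when $\pi'$ refines $\pi$. They respect products,
because $\xi_\pi$ is multiplicative under concatenation.
\end{proof}

\section{Unitary Equivalence}

\begin{lema}\label{iso}
Let $V$ be a presentation of a product system $E$, and construct $C$ from its
semigroup $Z$. There is an embedding $\Xi:E\to C$ which takes $V_t(u,v)$ to the
function $K\mapsto\la u,Kv\ra$ in $N_t$.
\end{lema}

\begin{proof}
Since $\mu_t$ has mean $Z_t$,
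\[
\la V_t(u,v),V_t(u',v')\ra=\la u',Z_t(|v'\ra\la v|)u\ra
=\int\overline{\la u,Kv\ra}\la u',Kv'\ra\,d\mu_t .
\]
So for each partition the map
$\bigotimes_iV_{t_i}(u_i,v_i)\mapsto\prod_i\la u_i,K_iv_i\ra$ extends to an
isometry into $N_\pi$. These isometries agree under refinement, because of the
two norm convergent expansions
\[
V_{s+t}(u,v)=\sum_jV_s(u,e_j)\otimes V_t(e_j,v),\qquad
\la u,KLv\ra=\sum_j\la u,Ke_j\ra\la e_j,Lv\ra .
\]
They respect concatenation, and the union of their domains is dense in $E_t$.
\end{proof}

\begin{thm}\label{embed}
Every Arveson system is isomorphic to a subsystem of a diagonalizable Arveson
system. If it has a unit, the larger system can be taken to be a system of
half-densities.
\end{thm}

\begin{proof}
Apply Lemma \ref{iso} and Proposition \ref{model} to the presentation given by
Theorem \ref{arveson}. Use case (b) of Theorem \ref{kraus} if there is a unit,
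and case (a) otherwise. The embedding is measurable, since it takes the total
family of measurable sections $V_t(e_i,e_j)$ to measurable sections.
\end{proof}

\begin{thm}\label{process}
Let $U$ satisfy {\bf A} and {\bf B$'$}. There are a stationary continuous product
of measure classes $(X_t)$, whose half-densities form an Arveson system, an
embedding $\Xi_t:\HH_{0,t}\to L^2(X_t)$, and random operators $K_t$ on $X_t$ with
half-densities as entries, such that
\[
\Xi_t\,U_t(u,v)\Omega=\la u,K_tv\ra,\qquad K_{s+t}(x,y)=K_s(x)K_t(y).
\]
The vector $\Xi_t\Omega$ is carried by an atom of $X_t$. With unit mass on this
atom, $K_t=T_t$ there.
\end{thm}

\begin{proof}
Apply Lemma \ref{iso} to the presentation in Lemma \ref{noise}, using case (b) with
the semigroup $T_t\oplus1$. Let $K_t$ be the matrix with entries
$\Xi_tU_t(e_i,e_j)\Omega$, $i,j\ge1$. The product rule follows from the first
expansion in the proof of Lemma \ref{iso}.

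The vector $\Xi_t\Omega$ is the function $\kappa(K)=\la e_0,Ke_0\ra$. We have
$\int|\kappa|^2d\mu_t=1$, and $\delta(T_t\oplus1)\le\mu_t$ already contributes
$1$. So $\kappa$ is carried by one point of $S$. In each $N_\pi$ the vector
$\Xi_t\Omega=\kappa\otimes\dots\otimes\kappa$ is then carried by one point. It is
therefore a common eigenvector of $\A_t$, that is, it is carried by an atom. The
value of $\la u,K_tv\ra$ on this atom is
$\la\Omega,U_t(u,v)\Omega\ra=\la u,T_tv\ra$.
\end{proof}

Under {\bf D} the spaces $\HH_{0,t}$ exhaust $\HH$, so the whole noise space is
represented in this way. Formula (\ref{traj}) is the case in which $X_t$ consists
of finite marked sets and the atom is the empty set.

\begin{rmrk}
\rm Theorem \ref{process} describes the noise and the action of $U$ on the vacuum.
It gives no formula for a generator, or for the action of $U$ on other vectors.
We also do not decide whether the line bundle in Theorem \ref{embed} can be
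dropped when there is no unit.
\end{rmrk}

\section{A unitary process whose noise is not diagonalizable}

The example is built by encoding one qubit in many, and repeating this at every
scale. The codes are chosen so that measuring their qubits separately gives an
almost uniformly distributed, and hence unsharp, measurement of the encoded
qubit.

\subsection{Random Codes}

A \emph{frame} in a finite dimensional Hilbert space $H$ is a measurable map
$g:X\to H$ on a $\sigma$-finite measure space with $\int|g\ra\la g|=1$.
Equivalently, $x\mapsto\la g,x\ra$ is an isometry $H\to L^2(X)$. Its adjoint is
$f\mapsto\int fg$. Tensor products of frames are frames, and so is $R^*g$ for an
isometry $R$ into $H$.

Let $Q=\mathbb C^2$. Let $\mathcal F_1$ and $\mathcal F_2$ be the spaces of
continuous functions on $Q$ with, respectively,
\[
\zeta(\lambda x)=\bar\lambda\zeta(x),\qquad F(\lambda x)=|\lambda|^2F(x)
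\qquad(\lambda\in\mathbb C).
\]
They are normed by the supremum on the unit sphere. The \emph{law} of a frame $g$
in $Q$ is the functional $F\mapsto\int F(g)$ on $\mathcal F_2$. The laws are the
positive measures $m$ on the projective line with $\int|x\ra\la x|\,dm=1$. They
form a compact convex set, defined by four real linear equations. Its extreme
points therefore have at most four atoms.

A standard complex Gaussian vector $\gamma$ in $Q$ is a frame. We write
$\boldsymbol\gamma$ for the tensor product of $k$ independent copies of $\gamma$.

\begin{lema}\label{code}
Let $\epsilon>0$, and let finitely many $F\in\mathcal F_2$ and
$\zeta\in\mathcal F_1$ be given. For all large $k$ there is an isometry
$R:Q\to Q^{\otimes k}$ with the following properties.
\begin{description}
\item[(a)] $\big|\int F(R^*(g_1\otimes\dots\otimes g_k))-\E F(\gamma)\big|<\epsilon$
for the given $F$ and all frames $g_1,\dots,g_k$ in $Q$.
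\item[(b)] $\big\|\E[\zeta(R^*\boldsymbol\gamma)\boldsymbol\gamma]
-R\,\E[\zeta(\gamma)\gamma]\big\|<\epsilon$ for the given $\zeta$.
\item[(c)] $\|R^*(J_1\otimes\dots\otimes J_k)R\|\le\frac12$ for all anti-linear
contractions $J_i$ on $Q$.
\end{description}
\end{lema}

\begin{proof}
Put $D=2^k$. Let $G$ be a $D\times2$ matrix of independent complex Gaussian
entries of variance $1/D$, and let $R=G(G^*G)^{-1/2}$. Then $R$ is distributed as
two columns of a Haar unitary, and $\|R-G\|_2\to0$ in probability, where
$\|\cdot\|_2$ is the Hilbert--Schmidt norm. We show that each property holds with
probability tending to one. We use concentration on the unitary group
\cite[Chapter 5]{me}: a real function of $R$ which is $L$-Lipschitz for
$\|\cdot\|_2$ deviates from its mean by more than $\delta$ with probability at
most $2\exp(-cD\delta^2/L^2)$, where $c>0$ is absolute.

The expressions in (a) and (b) are linear and bounded in $F$ and $\zeta$,
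uniformly in $k$, $R$ and the frames. So we may assume that $F=\phi^2$ with
$\phi\ge0$, and that $\phi$ and $\zeta$ are $L$-Lipschitz.

{\bf(a)} The integral is affine and continuous in the law of each $g_i$. Hence it
suffices to consider frames with four values. These are the columns of $B_i^*$,
for isometries $B_i:Q\to\mathbb C^4$. With $B=\bigotimes_iB_i$, the square root of
the integral is
\[
\Phi(R,B)=\Big(\sum_a\phi(R^*B^*e_a)^2\Big)^{1/2},
\]
where $e_a$ runs through the standard basis of $(\mathbb C^4)^{\otimes k}$. We have
\[
|\Phi(R,B)-\Phi(R',B')|\le L\|BR-B'R'\|_2
\le L\|R-R'\|_2+\sqrt2L\sum_i\|B_i-B_i'\| .
\]
For fixed $x$, the vector $R^*x$ has a unitarily invariant distribution with mean
square norm $2\|x\|^2/D$. Since $\sum_a\|B^*e_a\|^2=D$, this gives
$\E\,\Phi^2=\E F(\gamma)$. By concentration, the mean of $\Phi$ is within
$O(D^{-1/2})$ of $(\E F(\gamma))^{1/2}$. Now let each $B_i$ run through a
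$k^{-2}$-net of the isometries. This gives $e^{O(k\log k)}$ tuples. For each of
them a deviation of fixed size has probability at most $2e^{-c'2^k}$. The union
bound and the Lipschitz estimate prove (a).

{\bf(b)} If $\zeta=\la\cdot,x\ra$, both vectors equal $Rx$. Subtracting such a
function, we may assume that $\E[\zeta(\gamma)\gamma]=0$. By homogeneity $\zeta$
is odd and $\E[\zeta(\gamma)\bar\gamma]=0$. So its Hermite expansion starts in
degree three.

Since $\boldsymbol\gamma$ is a frame, replacing $R$ by $G$ changes
$\E[\zeta(R^*\boldsymbol\gamma)\boldsymbol\gamma]$ by at most $L\|R-G\|_2$. Let
$dx$ denote the distribution of a product of $k$ independent uniform unit
vectors. After the replacement the vector is
\[
v(G)=\sqrt D\int\zeta(\sqrt D\,G^*x)\,x\,dx .
\]
For unit vectors $x,y$, the vectors $\sqrt DG^*x$ and $\sqrt DG^*y$ are standard
Gaussian. After multiplying $y$ by a phase, their correlation is
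$|\la x,y\ra|$. Mehler's formula gives
\[
\E\|v(G)\|^2\le D\,\E|\zeta(\gamma)|^2\iint|\la x,y\ra|^4\,dx\,dy
=(2/3)^k\,\E|\zeta(\gamma)|^2 .
\]
Here we used that $|\la x,y\ra|^2$ is uniform on $[0,1]$ for a single qubit. This
proves (b).

{\bf(c)} Each of the four entries of $R^*(\bigotimes_iJ_i)R$ is $2$-Lipschitz in
$R$ and $1$-Lipschitz in each $J_i$. It changes sign under $R\mapsto iR$, so its
mean is zero. The net argument of (a) applies again.
\end{proof}

\subsection{A Tensor Product over a Tree}

Given isometries $R_n:Q\to Q^{\otimes k_n}$, $n\ge0$, consider the rooted tree in
which each vertex of level $n$ has $k_n$ children. Level $n$ has
$M_n=k_0\cdots k_{n-1}$ vertices. Let $\tr_n$ be the inductive limit of
\[
Q\xrightarrow{\;R_n\;}Q^{\otimes k_n}
\xrightarrow{\;R_{n+1}^{\otimes k_n}\;}Q^{\otimes k_nk_{n+1}}
\longrightarrow\cdots .
\]
Then $Q\subset\tr_n=\tr_{n+1}^{\otimes k_n}$. To a vertex $v$ of level $n$ we
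attach a copy $\tr_v$ of $\tr_n$. Thus $\tr_v=\bigotimes_c\tr_c$, where $c$ runs
through the children of $v$.

\begin{pro}\label{tree}
The $k_n\ge2$ and $R_n$ can be chosen so that the following hold.
\begin{description}
\item[(i)] Suppose that anti-linear contractions $J_v$ on $\tr_v$ are given for some
vertex and all its descendants, and that $J_v=\bigotimes_cJ_c$. Then they all
vanish.
\item[(ii)] There is no family of masas $\A_v$ on $\tr_v$, indexed by all vertices,
with $\A_v=\bar\bigotimes_c\A_c$.
\end{description}
\end{pro}

\begin{proof}
\emph{Choice of the codes.} Let $\zeta_0(x)=c\,\bar x_1^2x_2/\|x\|^2$, with $c$
chosen so that $\E|\zeta_0(\gamma)|^2=1$. Rotating the phase of $x_1$ shows that
$\E[\zeta_0(\gamma)\gamma]=0$. Suppose that $R_0,\dots,R_{n-1}$ have been chosen,
and let $\iota_n:Q\to Q^{\otimes M_n}$ be the resulting isometry. Put
\[
\zeta_n(x_1,\dots,x_{M_n})=\zeta_0\big(\iota_n^*(x_1\otimes\dots\otimes x_{M_n})\big).
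\]
This function is continuous and belongs to $\mathcal F_1$ in each variable. For a
family $g=(g_v)$ of $M_n$ frames in $Q$, define
\[
\eta_n(g)=\int\zeta_n\big((g_v)_v\big)\bigotimes_vg_v\ \in Q^{\otimes M_n}.
\]
It depends only on the laws of the $g_v$, and does so continuously. Write
$\eta_n(\gamma)$ for its value when all frames are Gaussian. Call a frame
\emph{$n$-encoded} if it has the form $R_n^*(g_1\otimes\dots\otimes g_{k_n})$ with
frames $g_i$. We choose $R_n$ so that Lemma \ref{code}(c) holds and
\begin{align}
\|\eta_n(g)-\eta_n(\gamma)\|&\le\tfrac14
\quad\text{whenever all $g_v$ are $n$-encoded},\label{c1}\\
\|\eta_{n+1}(\gamma)-R_n^{\otimes M_n}\eta_n(\gamma)\|&\le2^{-n-3}.\label{c2}
\end{align}
For $n=0$ we also require
\begin{equation}\label{c3}
\int|\zeta_0(g)|^2\ge\tfrac12\quad\text{for every $0$-encoded frame $g$}.
\end{equation}

Conditions (\ref{c1}) and (\ref{c3}) follow from Lemma \ref{code}(a) by
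continuity. For (\ref{c2}), note that
\[
\eta_{n+1}(\gamma)=\E\Big[\zeta_n\big((R_n^*\boldsymbol\gamma_v)_v\big)
\bigotimes_v\boldsymbol\gamma_v\Big]
\]
with independent copies $\boldsymbol\gamma_v$ of $\boldsymbol\gamma$. By the
Stone--Weierstrass theorem and averaging over phases, $\zeta_n$ is approximated
within any $\delta$, on the product of the unit spheres, by a finite sum of
products $\prod_v\zeta^v(x_v)$ with $\zeta^v\in\mathcal F_1$. This approximation
changes each vector in (\ref{c2}) by at most $2^{M_n/2}\delta$, whatever $R_n$
is. For a product function both vectors are tensor products over $v$, and Lemma
\ref{code}(b) applies to each factor. So (\ref{c2}) can be achieved.

{\bf(i)} Let $j_v$ be the compression of $J_v$ to $Q\subset\tr_v$. At level $n$ we
have $j_v=R_n^*(\bigotimes_cj_c)R_n$. By Lemma \ref{code}(c), the number
$s=\sup_v\|j_v\|\le1$ satisfies $s\le s^2/2$. So $s=0$. Hence the compression of
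$J_v$ to every stage of the inductive limit vanishes, and $J_v=0$.

{\bf(ii)} Suppose that such masas exist. Represent $\tr_v$ as $L^2(X_v)$, with
$\A_v=L^\infty(X_v)$. The inclusion $Q\subset\tr_v$ is then $x\mapsto\la g_v,x\ra$
for a frame $g_v$. Two such representations differ by an isomorphism of measure
classes and multiplication by a nowhere vanishing function. By homogeneity, the
law of $g_v$ does not depend on the representation. Neither does the vector
\[
\eta=\zeta_0(g_o)\in\tr_o,
\]
where $o$ is the root.

For a vertex of level $n$ we may use the product of the representations of its
children. This shows that $g_v$ is $n$-encoded. In particular
$\|\eta\|^2\ge\frac12$ by (\ref{c3}). For the root we may also use the product of
the representations at level $n$. Then $g_o=\iota_n^*\bigotimes_vg_v$, so
$\eta=\zeta_n((g_v)_v)$. Hence the orthogonal projection of $\eta$ onto
$Q^{\otimes M_n}\subset\tr_o$ is $\eta_n(g)$.

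Since $\eta_0(\gamma)=0$, (\ref{c2}) gives $\|\eta_n(\gamma)\|\le\frac14$. Then
(\ref{c1}) gives $\|\eta_n(g)\|\le\frac12$ for all $n$. The subspaces
$Q^{\otimes M_n}$ increase to a dense subspace of $\tr_o$. So
$\|\eta\|^2\le\frac14$, which is a contradiction.
\end{proof}

\subsection{The Stationary Noise and the Process}

Fix codes as in Proposition \ref{tree}. Put $l_0=\frac12$, $d_n=l_n/(2k_n)$ and
$l_{n+1}=d_n/4$. An \emph{$n$-cluster at $x$} is the following random compact
set. Choose points $x=x_1<\dots<x_{k_n}$ with independent spacings, uniform on
$[d_n,2d_n]$. Repeat this independently from each $x_i$ with $n+1$ in place of
$n$, and continue. Take the closure of the set of all points obtained.

An $n$-cluster at $x$ lies in $[x,x+l_n]$. For $m>n$ it is the union of $M_m/M_n$
$m$-clusters, separated by gaps of length at least $3l_m$. Since
$M_ml_m=8^{-m}l_0$, it has Lebesgue measure zero.

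Let $\lambda_n$ be the distribution of an $n$-cluster when $x$ is distributed
according to Lebesgue measure. Restrict $\sum_{j\ge0}\lambda_n^{\otimes j}$ to the
tuples $(Y_1,\dots,Y_j)$ with $\max Y_i<\min Y_{i+1}$. Let $\nu_n$ be the image of
this measure under the union map, and put
\[
\nu=\sum_{n\ge0}2^{-n-1}\nu_n .
\]
This is a translation invariant measure on the compact subsets of $\mathbb R$,
with $\nu\{\emptyset\}=1$. For an open interval $I$, its restriction $\nu_I$ to
$\{Y\subset I\}$ has mass at most $e^{|I|}$.

\begin{lema}\label{sets}
For $r<s<t$, the map $(Y,Y')\mapsto Y\cup Y'$ identifies the class of
$\nu_{(r,s)}\otimes\nu_{(s,t)}$ with the class of $\nu_{(r,t)}$.
\end{lema}

\begin{proof}
The positions of the $(n+1)$-clusters in a finite union of $n$-clusters have a
joint density. Given these positions, the $(n+1)$-clusters are independent. Hence
$\nu_n\ll\nu_{n+1}$. The image of the product of the restrictions of $\nu_n$ to
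$(r,s)$ and $(s,t)$ is dominated by $\nu_n$. This gives absolute continuity in
one direction.

Conversely, that image coincides with $\nu_n$ on the sets $Y\subset(r,t)$ whose
distance from $s$ exceeds $l_n$, since no $n$-cluster of such a set has points on
both sides of $s$. Almost every $Y$ avoids $s$, because clusters are Lebesgue
null and $\nu$ is translation invariant. Letting $n\to\infty$, and using
$\nu_m\ll\nu_n$ for $m\le n$, we get the other direction.
\end{proof}

Let $b_n(Y)$ be the number of pieces into which $Y$ is cut by its gaps longer than
$l_n$. For almost every $Y$ and all large $n$, these pieces are its $n$-clusters.
So $w(Y)=b_n(Y)/M_n$ is eventually independent of $n$. It is additive when $Y$ is
cut at a point outside $Y$. For $w=j/M_n$ put $\tr(w)=\tr_n^{\otimes j}$, with
$\tr(0)=\mathbb C$. This is independent of the way $w$ is written, and
$\tr(w+w')=\tr(w)\otimes\tr(w')$ associatively. Define
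\[
E_I=\bigoplus_wL^2\big(\{Y\subset I:\ w(Y)=w\},\nu\big)\otimes\tr(w).
\]
Thus $E_I$ is a direct integral over $Y$ with fibres $\tr(w(Y))$. Lemma
\ref{sets} gives associative unitaries $E_{(r,s)}\otimes E_{(s,t)}=E_{(r,t)}$: we
multiply sections, and then multiply by the square root of the Radon--Nikodym
derivative.

All these spaces lie in $E_{\mathbb R}$, on which translations act as a strongly
continuous unitary group $(\theta_t)$. The Radon--Nikodym derivatives can be
chosen jointly measurable in the end points. So $E_t=E_{(0,t)}$ is an Arveson
system. The indicator $\omega$ of $\{\emptyset\}$ is a unit.

\begin{thm}\label{counter}
The Arveson system $E$ is not diagonalizable. More strongly, there are no masas
$\A_I$ on $E_I$, for the open intervals $I\subset(0,1)$, with
$\A_{(r,t)}=\A_{(r,s)}\bar\otimes\A_{(s,t)}$. Moreover $E$ is the noise of a
unitary process satisfying {\bf A}, {\bf B$'$} and {\bf D}.
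\end{thm}

\begin{proof}
Suppose that such masas exist. We first show that they contain all bounded
functions of $Y$, and then reach a contradiction in a single fibre.

\emph{Step 1.} Define an anti-linear contraction $J_I$ on $E_I$ by
$J_Ia\omega=a^*\omega$ for $a\in\A_I$, and $J_I=0$ on $(\A_I\omega)^\perp$. It is
well defined because $\A_I$ is abelian. We have
$J_{(r,t)}=J_{(r,s)}\otimes J_{(s,t)}$, and $J_I$ commutes with
$|\omega\ra\la\omega|$. Hence $J_I$ commutes with the indicators of the events
$\{Y\cap I'=\emptyset\}$, for open intervals $I'\subset I$. These events generate
the Borel $\sigma$-field. So $J_I$ is a direct integral of anti-linear
contractions $J_I(Y)$ on $\tr(w(Y))$, and $J_I(\emptyset)$ is complex conjugation
on $\mathbb C$.

For almost every $Y$ and all rational $r<s<t$ in $[0,1]$,
\begin{equation}\label{fibre}
J_{(r,t)}(Y\cap(r,t))=J_{(r,s)}(Y\cap(r,s))\otimes J_{(s,t)}(Y\cap(s,t)).
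\end{equation}
Fix such a $Y\neq\emptyset$, and one of the clusters of which it is the union. Each
subcluster $v$ of this cluster equals $Y\cap I$ for some interval $I$ with
rational end points. Put $J_v=J_I(Y\cap I)$. By (\ref{fibre}) this does not depend
on $I$, and $J_v=\bigotimes_cJ_c$. Proposition \ref{tree}(i) gives $J_v=0$.

Thus $J_{(0,1)}(Y)=0$ for almost every $Y\ne\emptyset$. Since $J_I$ is isometric on
$\A_I\omega$, we get $\A_{(0,1)}\omega=\mathbb C\omega$, and therefore
$\A_I\omega=\mathbb C\omega$ for every $I$. So $|\omega\ra\la\omega|$ commutes with
$\A_I$, and belongs to it by maximality. Hence $\A_I$ contains the indicators of
all the events $\{Y\cap I'=\emptyset\}$, and thus $L^\infty(\nu_I)$.

\emph{Step 2.} A masa which contains the diagonal algebra of a direct integral is
a direct integral of masas \cite[Part II, Chapter 3]{di}. So we obtain masas
$\A_I(Y)$ on $\tr(w(Y))$. By uniqueness of the decomposition, they satisfy the
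analogue of (\ref{fibre}) for almost every $Y$ and all rational $r<s<t$. The sets
$Y\subset(0,1)$ which consist of a single $0$-cluster have positive measure. For
almost every such $Y$ we attach a masa to each subcluster, as in Step 1. This
contradicts Proposition \ref{tree}(ii).

\emph{Step 3.} We construct the process. It is a delay line, related to the
rotation group used in \cite{li}. Let $\h=E_1$, $\HH=E_{(0,\infty)}$ and
$\Omega=\omega$. Let $u_t$ be the unitary on $\h\otimes E_t$ given by
\[
E_1\otimes E_t\xrightarrow{\ \text{flip}\ }E_t\otimes E_1=E_{1+t}=E_1\otimes E_t .
\]
Let $U_{s,t}$ be $u_{t-s}$ acting on $\h$ and on the factor $E_{(s,t)}$ of $\HH$.
Associativity of the product gives {\bf A1}. The entries of $U_{s,t}$ act only on
$E_{(s,t)}$, and $\Omega$ is a translation invariant product vector. This gives
{\bf A2} and {\bf A3}. Next,
\[
\la\Omega,U_t(u,v)\Omega\ra=\la u\otimes\omega_t,\omega_t\otimes v\ra
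=\la u,\theta_tv\ra\longrightarrow\la u,v\ra ,
\]
which is {\bf B$'$}. Finally let $t<1$, $x\in E_t$ and $v=\omega_{1-t}\otimes x$.
Then $\omega_t\otimes v=\omega_1\otimes x$, so $U_t(\omega_1,v)\Omega=x$. Hence
$\HH_{0,t}=E_t$ for $t<1$, and by taking products for all $t$. This proves
{\bf D} and identifies the noise with $E$.
\end{proof}

In particular this process is not an HP flow. Its noise is not isomorphic to the
system of any continuous product of measure classes, stationary or not, with or
without a line bundle. By Theorem \ref{process} it is nevertheless a subsystem of
a system of half-densities.

\end{document}
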